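\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\tn}[1]{{|\!|\!|}#1{|\!|\!|}}
\newcommand{\av}[1]{\langle#1\rangle}
\def\p{\partial}
\def\dt{\partial_t}
\def\g{\mathfrak g}
\def\fa{\mathfrak a}
\def\n{\mathbf n}
\def\nP{\nabla^\Phi}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\cB{\mathcal B}
\def\cK{\mathcal K}
\def\cG{\mathcal G}
\def\cC{\mathcal C}
\def\PP{\mathbb P}
\def\bS{\mathbb S}
\def\GG{\mathbb G}
\def\sM{\mathsf M}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\title[Breakdown for small free-boundary Euler flows]{Finite-time Breakdown of the Free-boundary Incompressible Euler Equations with Gravity for Small Smooth Data}
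\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q31, 35R35, 76B03, 76B15, 76E05.}
\keywords{Free boundary problems; Euler equations; Water waves with vorticity; Taylor sign condition; Breakdown.}

\begin{document}

\begin{abstract}
We study the three-dimensional incompressible Euler equations in a horizontally periodic layer with a flat bottom and a free upper surface, under gravity and without surface tension. We prove that, once vorticity is allowed, this problem is not globally well-posed around the equilibrium. Every Sobolev neighborhood of the state of rest contains a nonempty open set of smooth data for which the Taylor sign condition is lost in finite time, while the velocity and the slope of the surface remain small. For a residual subset of these data, no sufficiently differentiable solution exists beyond that time. The proof uses a slow vortex to build a thin shear layer just below the surface. The Reynolds stress of the Kelvin--Helmholtz instability of this layer then produces a pressure gradient stronger than gravity.
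\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation in Eulerian coordinates}

Let $\mathbb T=\mathbb R/\mathbb Z$. An incompressible inviscid fluid fills the region
\[
\Omega(t)=\{y=(y_h,y_3)\in\mathbb T^2\times\mathbb R\mid -1<y_3<\eta(t,y_h)\}
\]
below the free surface $\Sigma(t)=\{y_3=\eta(t,y_h)\}$. The velocity $u$, the pressure $p$ and the height $\eta$ solve
\begin{equation}\label{euler}
\begin{cases}
\dt u+u\cdot\nabla u+\nabla p=-ge_3,\quad \Div u=0&\text{in }\Omega(t)\\
\dt\eta=u_3-u_h\cdot\nabla_h\eta,\quad p=0&\text{on }\Sigma(t)\\
u_3=0&\text{on }\{y_3=-1\}\\
(\eta,u)|_{t=0}=(\eta_0,u_0),
\end{cases}
\end{equation}
where $g>0$ is the acceleration of gravity. The equilibrium is $\eta=0$, $u=0$, $p=-gy_3$.

Let $\mathcal X$ be the set of $C^\infty$ pairs $(\eta_0,u_0)$ such that $\eta_0>-1$, $\int_{\mathbb T^2}\eta_0=0$, $\Div u_0=0$ and $u_{0,3}=0$ on the bottom. We flatten $\Omega(0)$ by a map that is affine in $y_3$, and give $\mathcal X$ the resulting $C^\infty$ topology. Then $\mathcal X$ is a relatively closed subset of an open set in a Fr\'echet space, and so it is a Baire space.

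\subsection{Physical energy law and the Taylor sign condition}

Smooth solutions of \eqref{euler} satisfy
\[
\frac{d}{dt}\Big(\int_{\Omega(t)}|u|^2+g\int_{\mathbb T^2}\eta^2\Big)=0.
\]
In the energies of higher order, the constant $g$ is replaced by the Taylor coefficient
\[
a=-\p_3p|_{\Sigma(t)}=g+(\dt+u\cdot\nabla)u_3|_{\Sigma(t)}.
\]
The Taylor sign condition $a>0$ says that no particle on the surface accelerates downward as fast as in free fall. It holds initially for small data. The issue in this paper is whether it persists.

\subsection{Related works}

For irrotational flows the sign condition is automatic in infinite depth and over a flat bottom, see Wu \cite{Wu1} and Lannes \cite{La}. For rotational flows it is a hypothesis. Under it, a priori estimates are due to Christodoulou and Lindblad \cite{CL}, and local well-posedness to Lindblad \cite{Li} and Coutand and Shkoller \cite{CS1}. Low regularity results and continuation criteria were obtained by Wang, Zhang, Zhao and Zheng \cite{WZZZ} and by Ifrim, Pineau, Tataru and Taylor \cite{IPTT}. Ebin \cite{Eb} showed that the problem can be ill-posed when the condition fails.

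Small irrotational data on a horizontally unbounded domain give global solutions, by dispersion. We refer to Wu \cite{Wu2}, Germain, Masmoudi and Shatah \cite{GMS}, Ionescu and Pusateri \cite{IP}, Alazard and Delort \cite{AD}, and Ifrim, Pineau and Tataru \cite{IPT}. With vorticity, Ginsberg and Pusateri \cite{GP} obtained a lifespan almost as long as the inverse of the size of the vorticity. Wang and Xin \cite{WX} proved global well-posedness near equilibrium for a rotational inviscid fluid in a periodic slab, with surface tension, when the fluid is a resistive conductor in a transversal magnetic field. They pointed out that for the free-boundary Euler equations themselves, global well-posedness for general small data was an open question. We answer this question in the negative for gravity waves.

The known mechanisms of breakdown at a free boundary start far from equilibrium. They include the splash singularities of \cite{CCFGG,CS2} and the cavity collapse of \cite{LY}. The closest result to ours is that of Su \cite{Su}. He constructed two-dimensional Gevrey solutions whose Taylor coefficient changes sign, driven by a strong pair of point vortices moving toward the surface. For small two-dimensional data, Hu, Luo and Yao \cite{HLY} and Tu \cite{Tu} proved growth of the vorticity gradient, and Langella, Maspero, Murgante and Terracina \cite{LMMT} proved growth of Sobolev norms. These growth results do not bound the lifespan.

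Without a free boundary, blowup for the three-dimensional Euler equations was proved by Elgindi \cite{El} for $C^{1,\alpha}$ data and by Chen and Hou \cite{CH} in a cylinder. Constructions from smooth data on $\mathbb R^3$ and $\mathbb T^3$ have recently been given by OpenAI \cite{O} (see also Zheng's exposition \cite{Z}) and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. We use none of these theorems, but we borrow an idea from \cite{O}, as explained in Section \ref{sec_strategy}. The breakdown found here is of another kind: it takes place at the surface, all derivatives stay bounded up to the critical time, and the loss of the sign condition is stable under perturbation of the data.

\section{Main results}

\subsection{Reformulation around a background flow}\label{sec_ref}

Let $\delta>0$ be small. We measure lengths in units of $\delta$ and velocities in units of $\delta^{1/100}$. The system \eqref{euler} keeps its form, with gravity and equilibrium domain
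\[
\g=g\delta^{49/50},\qquad \Omega=(\mathbb R/\delta^{-1}\mathbb Z)^2\times(-\delta^{-1},0).
\]
The top and the bottom of $\Omega$ are denoted by $\Sigma$ and $\Sigma_-$.

Let $(\bar u,\bar p)$ be a smooth solution of the Euler equations without gravity in $\Omega$, vanishing near $\Sigma\cup\Sigma_-$. It will be chosen in Section \ref{sec_back}. With the pressure $\bar P=\bar p-\g x_3$, it solves the free boundary problem with a flat surface. Let $\bar X$ be its flow map, and set
\[
D=\dt+\bar u\cdot\nabla,\qquad H=\nabla^2\bar p,\qquad \cL=D^2+H.
\]
We describe any other solution by volume preserving maps $\Phi(t)=\mathrm{id}+\zeta(t):\Omega\to\Omega(t)$ such that the curves $\Phi(t,\bar X(t,x))$ are its particle paths. Moser's construction \cite{Mo} gives a horizontal diffeomorphism $\varphi$ with $(1+\delta\eta_0\circ\varphi)\det\nabla_h\varphi=1$, and we take
\begin{equation}\label{moser}
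\Phi(0,x)=\big(\varphi(x_h),\ x_3+(1+\delta x_3)\eta_0(\varphi(x_h))\big).
\end{equation}
This map depends continuously on $\eta_0$ in $C^\infty$, and is the identity if $\eta_0=0$.

Write $(\nabla\Phi)_{ij}=\p_j\Phi_i$, $\nP=(\nabla\Phi)^{-T}\nabla$, $V=D\Phi=u\circ\Phi$ and $Q=p\circ\Phi$. The operators $D$ and $\nP$ are the pull-backs of $\dt+u\cdot\nabla$ and $\nabla$. The equations become
\begin{equation}\label{lag}
DV+\nP Q=-\g e_3,\quad\det\nabla\Phi=1\ \text{ in }\Omega,\qquad Q=0\text{ on }\Sigma,\qquad \zeta_3=0\text{ on }\Sigma_-.
\end{equation}
Let $\n=\nP x_3=\p_1\Phi\times\p_2\Phi$. We regard $a$ as a function on $\Sigma$. There $D=\dt$, and
\begin{equation}\label{taylor}
a=\g+\dt^2\zeta_3,\qquad \nP Q=-\fa\,\n,\qquad\text{where }\fa:=a/\n_3 .
\end{equation}

We also need approximate solutions. One has $\det(I+\nabla\zeta)=1+\Div(\zeta+Z(\zeta))$ with
\[
Z(\zeta)=\tfrac12(\zeta\Div\zeta-\zeta\cdot\nabla\zeta)+\tfrac13(\operatorname{cof}\nabla\zeta)^T\zeta,
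\]
and $Z_3(\zeta)=0$ on $\Sigma_-$ if $\zeta_3=0$ there. We say that $\zeta$ \emph{has defect} $f=(f^1,f^2)$ if, for some $q$,
\begin{equation}\label{defect}
\begin{cases}
\cL\zeta+(\nabla\zeta)^TD^2\zeta+\nabla q=f^1,\quad \Div(\zeta+Z(\zeta))=\Div f^2&\text{in }\Omega\\
q=\g\zeta_3\ \text{ on }\Sigma,\qquad \zeta_3=f^2_3=0\ \text{ on }\Sigma_-.
\end{cases}
\end{equation}
With $Q=\bar P+q+\zeta\cdot\nabla\bar P$, the first equation reads $(\nabla\Phi)^T(DV+\g e_3)+\nabla Q=f^1$, and $Q=0$ on $\Sigma$. Thus zero defect is the same as \eqref{lag}. The linearized problem is
\begin{equation}\label{lin}
\cL\xi+\nabla q=f^1,\quad\Div\xi=\Div f^2\ \text{ in }\Omega,\qquad q=\g\xi_3\text{ on }\Sigma,\qquad\xi_3=0\text{ on }\Sigma_-,
\end{equation}
always with $f_3^2=0$ on $\Sigma_-$. Subtracting $(f^2,\g f^2_3)$ from $(\xi,q)$ reduces it to the case $f^2=0$. If $\zeta$ has defect $f$ and $\xi$ solves \eqref{lin}, then
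\begin{equation}\label{rule}
\zeta-\xi\text{ has defect }\mathcal N(\zeta-\xi)-\mathcal N(\zeta),\qquad \mathcal N(\zeta):=\big((\nabla\zeta)^TD^2\zeta,\,Z(\zeta)\big).
\end{equation}

\subsection{Statement of the results}

The theorem is stated in the original variables. A \emph{$C^{30}$ solution} of \eqref{euler} on $[0,T']$ is one for which $\eta$, $u$ and $p$ are of class $C^{30}$ in space and time, up to the boundary. No sign condition is imposed on it.

\begin{thm}\label{main}
Let $g>0$ and let $s\ge3$ be an integer. There exist $\varepsilon_0>0$ and $N>0$ with the following property. For each $0<\varepsilon<\varepsilon_0$ there is a nonempty open set $\mathcal U\subset\mathcal X$, whose elements satisfy
\[
\norm{\eta_0}_{H^s(\mathbb T^2)}+\norm{u_0}_{H^s(\Omega(0))}<\varepsilon,\qquad a|_{t=0}>g/2,
\]
such that the following holds.
\begin{enumerate}
\item For every datum in $\mathcal U$ there is a time $T_*\le\varepsilon^{-N}$ such that \eqref{euler} has a unique $C^{30}$ solution on $[0,T_*]$. This solution is $C^\infty$, it obeys $\norm{u}_{L^\infty}+\norm{\eta}_{C^1}<\varepsilon$ at each time, and
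\[
a>0\ \text{ for }t<T_*,\qquad \min a(T_*)=0.
\]
The material derivative of $a$ is negative at every zero of $a(T_*)$.
\item For every datum in a residual subset of $\mathcal U$, the problem \eqref{euler} has no $C^{30}$ solution on $[0,T']$ for any $T'>T_*$.
\end{enumerate}
In particular, the equilibrium is a $C^\infty$ limit of data that admit no global smooth solution.
\end{thm}

\begin{rem}
No symmetry is imposed on the data in $\mathcal U$. The continuation criteria of \cite{WZZZ,IPTT} list the vanishing of $a$ among the possible causes of breakdown. Theorem \ref{main} shows that it occurs, with every other quantity under control, for data arbitrarily close to rest.
\end{rem}

\begin{rem}
The proof uses three dimensions, horizontal periodicity and the absence of surface tension. With surface tension, which is included in \cite{WX}, local well-posedness does not need the sign condition, so the present mechanism gives no breakdown. That case is not settled here, and neither are the two-dimensional case and the case of localized data on $\mathbb R^2$.
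\end{rem}

\subsection{Strategy of the proof}\label{sec_strategy}

A velocity of size $\varepsilon$ can compete with gravity only if it varies on a length scale $\varepsilon^2$ or less. We create such a scale with an exact solution that is independent of $x_2$. For these solutions $\bar u_2$ is a passive scalar, as in the examples of DiPerna and Majda \cite{DM}. A very slow, compactly supported vortex carries a current in the $x_2$ direction up toward the surface. At a late time $T$ the edge of the current is a shear layer of thickness $1$, in the units of Section \ref{sec_ref}, at depth $L=\delta^{-1/20}$. The surface is still exactly flat, and $a=\g$.

The layer is unstable. We place on it a packet of the fastest growing mode, with width $L$ and final amplitude $\theta$. The mode itself is exponentially small at the surface. Its mean Reynolds stress, however, changes $a$ by an amount of order $\theta^2L^{-2}$, with both signs. This is of order $\g$ for $\theta=\g^{1/2}L$. Since $\theta$ is a positive power of $\delta$, the flow stays weakly nonlinear, and an expansion in the manner of Grenier \cite{Gr} describes it on an interval of length $O(\log\frac1\delta)$ before $T$.

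The main difficulty is to connect this packet to small data at $t=0$. The packet starts with a size that is a power of $\delta$, whereas solving backward over $[0,T]$ may cost a factor $e^{CT}$, with $T$ a negative power of $\delta$. We therefore split the displacement into a part tangent to the boundary and a harmonic gradient. For the first part we solve a two-point boundary value problem in time, which is coercive because $H\le T^{-2}$. This use of an upper bound on the pressure Hessian to select the past of a packet, and the use of Gevrey estimates to make the error exponentially small, are ideas of \cite{O,Z}. The coercivity goes back to the least action principle, see Brenier \cite{Br}. For the second part, which carries the gravity waves, coercivity fails, and we solve an initial value problem. The two problems are weakly coupled. Waves that oscillate in $x_2$ barely reach the support of $\bar u$, and the other waves are much faster than the vortex.

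To pass to exact solutions we use energy estimates that need only $a\ge0$ and $\dt a\le Ca$, and so hold up to the time when $a$ vanishes. Finally, suppose that a nonmeagre set of solutions could be continued past $T_*$. By Baire's theorem, an open set of them could be continued with a uniform bound. Logarithmic convexity, as in \cite{AN,Le}, turns this bound into a stability estimate, and a short surface wave placed at a zero of $a(T_*)$ violates it.

\subsection{Notation}

Lemma \ref{shear} fixes a wave number $\kappa$, and we require $\kappa/(2\pi\delta)\in\mathbb N$. In Sections \ref{sec_packet}, \ref{sec_past} and \ref{sec_one}, all functions are $2\pi/\kappa$-periodic in $x_2$ and norms are taken over one period. Afterwards $\delta$ is fixed and norms are taken over all of $\Omega$. Section \ref{sec_apriori} and the appendix apply in both settings. We write $\norm{\cdot}_m$ for the $H^m$ norm, $(\cdot,\cdot)$ for the $L^2$ inner product, $\av{\cdot}$ for the average in $x_2$, and
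\[
\tn{\zeta}_m=\norm{\zeta}_m+\norm{D\zeta}_m .
\]
Three large integers appear: $n_1=s+10$, then $n_2$, then $n_3$. They are chosen in this order, and $\delta$ is chosen last. Until $\delta$ is fixed, constants are independent of it. An exponent $C$ in a power $\delta^{\pm C}$ may depend on $n_1$, but never on $n_2$ or $n_3$. A function is called Gevrey if its derivatives of order $m$ are bounded by $C^{1+m}m!^2$.

\subsection{Organization of the paper}

Section \ref{sec_back} constructs the background flow, and Section \ref{sec_apriori} gives the a priori estimates. The approximate solution is built near $T$ in Section \ref{sec_packet} and extended back to $t=0$ in Section \ref{sec_past}. The two assertions of Theorem \ref{main} are proved in Sections \ref{sec_loss} and \ref{sec_non}. Appendix \ref{app} contains the analytic tools.

\section{The background flow}\label{sec_back}

\subsection{An unstable shear layer}

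For a profile $U(z)$, where $z$ is the vertical variable, let $D_0=\dt+U\p_2$. If $w=D_0\xi-\xi_3U'e_2$, then
\begin{equation}\label{wxi}
D_0^2\xi=D_0w+w_3U'e_2,\qquad\Div w=D_0\Div\xi .
\end{equation}
The next lemma rests on classical arguments of Rayleigh, Howard and Squire, see \cite{DR}.

\begin{lem}\label{shear}
There exist a Gevrey function $U$, with $U=2$ for $z\le-2$ and $U=0$ for $z\ge2$, and numbers $\kappa>0$ and $\lambda_*\in\mathbb C$ with $\lambda:=\re\lambda_*>0$, such that the following holds.
\begin{enumerate}
\item The system $D_0^2\xi+\nabla q=0$, $\Div\xi=0$ has a solution $e^{\lambda_*t+i\kappa x_2}(\hat\xi,\hat q)(z)$ with $\hat\xi_1=0$ and $\hat\xi_3\not\equiv0$. All derivatives of $\hat\xi$ and $\hat q$ decay exponentially.
\item For each integer $n\ne0$ and each $\nu>0$, the solution operator of $D_0w+w_3U'e_2+\nabla q=0$, $\Div w=0$ on $e^{in\kappa x_2}L^2(\mathbb R^2)$ has norm at most $C_{n,\nu}e^{(\lambda+\nu)t}$ for $t\ge0$.
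\end{enumerate}
\end{lem}

\begin{proof}
On fields $e^{ikx_2}(w_2,w_3)(z)$ with $k>0$, the generator is
\[
A_k=-P_k(ikU+U'e_2\otimes e_3)P_k,
\]
where $P_k$ is the Leray projection. It is bounded on $L^2(\mathbb R)$ and norm continuous in $k$. The vertical component of $P_kw$ lies in $H^1$. Hence $A_k$ is skew-adjoint up to a compact operator, and it depends continuously on $(U,U')\in L^\infty\times L^2$. Its spectrum off the imaginary axis consists of isolated eigenvalues. The spectral abscissa $\Lambda(k)$ is upper semicontinuous, and it is the growth bound of $e^{tA_k}$.

An eigenfunction with eigenvalue $\lambda_*=-ikc$ solves
\begin{equation}\label{ray}
(U-c)(w_3''-k^2w_3)=U''w_3 .
\end{equation}
Consider first the continuous profile that equals $1-z$ on $[-1,1]$ and is constant on either side. For $k=1/2$ and $w_3=c_+e^{-k|z-1|}+c_-e^{-k|z+1|}$, equation \eqref{ray} reads $(c-1)c_+=c_-/e$ and $(1-c)c_-=c_+/e$. It has a nonzero solution for $c=1+i/e$. Let $U$ be a Gevrey mollification of this profile, close enough to it that $\Lambda(1/2)>0$.

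Let $\re\lambda_*>0$. Since $\norm{w_3}_0\le k^{-2}\norm{w_3''-k^2w_3}_0$, \eqref{ray} gives $\re\lambda_*\le\norm{U''}_{L^\infty}/k$. Set $\hat\xi_3=w_3/(\lambda_*+ikU)$ and $\hat\xi_2=i\hat\xi_3'/k$. By \eqref{wxi} this gives a solution as in (1), with $k$ in place of $\kappa$. Pairing its equation with $\hat\xi$ yields $\int(\lambda_*+ikU)^2|\hat\xi|^2=0$, whence $|\lambda_*|\le3k\norm{U}_{L^\infty}$. So $\Lambda(k)\to0$ as $k\to0$ or $k\to\infty$, and $\Lambda$ attains a positive maximum $\lambda$ at some $\kappa$. This proves (1).

For (2) we may assume $n>0$. Take the Fourier transform in $x_1$ and let $k=|(k_1,n\kappa)|\ge n\kappa$. The component of $w$ along $(k_1,n\kappa,0)$ and $w_3$ evolve with generator $(n\kappa/k)A_k$. For large $k$ the required bound follows from $\norm{e^{tA_k}}\le e^{\norm{U'}_{L^\infty}t}$. For the remaining $k$ it follows from $\Lambda\le\lambda$, norm continuity and compactness. The last component solves $(\dt+in\kappa U)w_\perp=\pm(k_1/k)U'w_3$ and obeys the same bound.
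\end{proof}

\subsection{Formation of the layer}

Set
\[
L=\delta^{-1/20},\qquad R=\frac1{4\delta},\qquad\mu=\delta^{n_1},\qquad T=\frac1\mu,\qquad z=x_3+L .
\]
We take $|x_1|\le1/(2\delta)$ and use the polar coordinates $x_1=r\sin\vartheta$, $z+R=r\cos\vartheta$. Fix three Gevrey functions:
\begin{itemize}
\item $W$ is nonincreasing, $W=1$ on $(-\infty,-3]$, $W=0$ on $[3,\infty)$, and $W(z)=\frac34-\frac z{20}$ on $[-2,2]$;
\item $h_1$ is supported in $[-\frac1{100},\frac1{100}]$ and equals $1$ near $0$;
\item $h_2$ is $2\pi$-periodic, supported in $[\frac12,\frac32]$ modulo $2\pi$, and $h_2(\vartheta)=U(15-20\vartheta)$ on $[0,1]$.
\end{itemize}
Then $h_2\circ W=U$. Writing $\p_\vartheta$ for the rotation vector field, define
\begin{gather*}
\bar u=\bar v+he_2,\qquad\bar v=-\mu W(r-R)\p_\vartheta,\qquad\bar p=-\mu^2\int_r^\infty W(r'-R)^2r'\,dr',\\
h=h_1(\delta(r-R))\,h_2\big(\vartheta+\mu tW(r-R)\big).
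\end{gather*}
The pair $(\bar v,\bar p)$ is a steady planar Euler flow, and $(\dt+\bar v\cdot\nabla)h=0$. Hence $(\bar u,\bar p)$ solves the Euler equations for all time. It is supported in the invariant set
\begin{equation}\label{core}
\cC=\{r\le R+3\}\cup\operatorname{supp}h(0)\subset\{|x_1|\le0.3/\delta,\ -0.6/\delta\le x_3\le3-L\}.
\end{equation}
Its flow map is $\bar X:(r,\vartheta,x_2)\mapsto(r,\vartheta-\mu tW(r-R),x_2+th(0))$. The matrix $\sM=\nabla\bar X$ equals $I$ outside $\cC$.

\begin{lem}\label{back}
For $0\le t\le2T$ and all space-time multi-indices $\alpha$,
\begin{gather}
|\p^\alpha\bar u|+|\p^\alpha\nabla\bar P|\le C^{1+|\alpha|}|\alpha|!^2,\qquad|\p^\alpha\sM^{\pm1}|+|\p^\alpha(H\circ\bar X)|\le\delta^{-C(1+|\alpha|)}|\alpha|!^2,\label{b1}\\
|\p^\alpha\bar v|\le C_\alpha\mu/\delta,\qquad|\p^\alpha H|\le C_\alpha\mu^2/\delta,\qquad H\le\mu^2I.\label{b2}
\end{gather}
For $|t-T|\le L$,
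\begin{equation}\label{b3}
|\p^\alpha(h-U(z))|\le C_\alpha\delta(1+x_1^2+z^2).
\end{equation}
\end{lem}

\begin{proof}
The derivative bounds in \eqref{b1} and \eqref{b2} follow from the formulas. The eigenvalues of $H$ are $0$, $\mu^2W^2$ and $\mu^2(W^2+2rWW')$, and $WW'\le0$. For \eqref{b3} we may assume $x_1^2+z^2\le\delta^{-1}$. In that region $h_1=1$, and the functions $r-R-z$, $\vartheta$, $\mu t-1$ and their derivatives are $O(\delta(1+x_1^2))$. It remains to use $h_2\circ W=U$.
\end{proof}

\section{A priori estimates with a degenerate Taylor coefficient}\label{sec_apriori}

In this section $m\ge20$, and $\zeta$ is a smooth solution of \eqref{lag} on $[t_0,t_1]\subset[0,2T]$ with
\begin{equation}\label{apr}
\tn{\zeta}_{m-1}\le M .
\end{equation}
Constants depend on $m$ and $M$. They do not depend on $\delta$ or on a lower bound for $a$.

\subsection{Estimates of high order}

\begin{lem}\label{press}
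For $10\le j\le m$ and $i\le4$,
\[
\norm{\nabla(Q-\bar P)}_{j-1}+\norm{D^2\zeta}_{j-1}+\norm{\dt^i\zeta}_{j-i}\lesssim\tn{\zeta}_j .
\]
For two solutions satisfying \eqref{apr}, one has $|a-\tilde a|\lesssim\tn{\zeta-\tilde\zeta}_{10}$.
\end{lem}

\begin{proof}
The field $\dt u$ is divergence free and tangent to the bottom. Therefore
\[
(\nP Q+\g e_3+V\cdot\nP V,\nP\phi)=0\qquad\text{whenever }\phi|_\Sigma=0.
\]
Subtracting the same identity for $\zeta=0$ gives $(\nP(Q-\bar P),\nP\phi)=(F,\nabla\phi)$. Here $F$ is a polynomial in $(\nabla\zeta,D\zeta,\nabla D\zeta)$ without constant term, whose coefficients have bounded derivatives. So $\norm{F}_{j-1}\lesssim\tn\zeta_j$. Testing with $Q-\bar P$, before and after horizontal differentiation, controls the horizontal derivatives of $\nabla(Q-\bar P)$. The equation then gives the vertical ones. Only gradients occur, so the constants are uniform in $\delta$. Next, $D^2\zeta=\nabla\bar P-\nP Q$, and higher time derivatives are estimated by differentiating the elliptic problem in $t$. The last assertion follows by subtracting the elliptic problems for the two solutions.
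\end{proof}

For horizontal multi-indices $\alpha\in\mathbb N^2$ with $|\alpha|=m$, we use Alinhac's good unknowns \cite{Al},
\[
V^\alpha=\p^\alpha V-\p^\alpha\zeta\cdot\nP V,\qquad Q^\alpha=\p^\alpha Q-\p^\alpha\zeta\cdot\nP Q,
\]
and an energy of the type introduced in \cite{CL},
\[
\mathcal E_m=\delta^{-3}+\norm{\zeta}_m^2+\norm{\curl^\Phi V}_{m-1}^2+\sum_\alpha\Big(\norm{V^\alpha}_0^2+\int_\Sigma\fa\,(\p^\alpha\zeta\cdot\n)^2\Big).
\]
The term $\delta^{-3}$ accounts for the norms of the background flow. Since $D\n=-(\nP V)^T\n$, every vector field $w$ satisfies
\begin{equation}\label{lie}
(Dw-w\cdot\nP V)\cdot\n=D(w\cdot\n),\qquad\Div^\Phi(Dw-w\cdot\nP V)=D\Div^\Phi w .
\end{equation}

\begin{prop}\label{high}
Assume that $|\nabla\zeta|\le1/2$, $a\ge0$ and $\dt a\le\gamma(t)a$, with $\gamma\ge1$. Then
\[
\tn\zeta_m^2\lesssim\mathcal E_m\lesssim\delta^{-3}+\tn\zeta_{m+1}^2,\qquad\frac d{dt}\mathcal E_m\lesssim\gamma\,\mathcal E_m .
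\]
\end{prop}

\begin{proof}
Since $\Div^\Phi V=0$, the vector $\p_3V$ is a linear combination of $\nabla_hV$ and $\curl^\Phi V$, with coefficients that are smooth in $\nabla\Phi$. Induction on the number of vertical derivatives gives $\norm{V}_m^2\lesssim\mathcal E_m$, and so the first inequality. The second follows from the trace theorem.

Write $\mathcal R$ for terms whose $L^2$ norm is $O(\mathcal E_m^{1/2})$. For $F=V$ or $F=Q$, the Leibniz rule gives
\[
\p^\alpha\nP F=\nP(\p^\alpha F-\p^\alpha\zeta\cdot\nP F)+\mathcal R .
\]
Indeed, the terms with $m+1$ derivatives on one factor are the same on both sides. In each other term at most one factor has more than $m/2+2$ derivatives, and the rest are bounded by \eqref{apr} and Lemma \ref{press}. Hence
\[
DV^\alpha+\nP Q^\alpha=\mathcal R,\qquad\Div^\Phi V^\alpha=\mathcal R,\qquad Q^\alpha=\mathcal R .
\]
On $\Sigma_-$ one has $V_3^\alpha=0$. On $\Sigma$, \eqref{taylor} and \eqref{lie} give $Q^\alpha=\fa\,\p^\alpha\zeta\cdot\n$ and $V^\alpha\cdot\n=\dt(\p^\alpha\zeta\cdot\n)$, with no remainder. Integration by parts yields
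\[
\frac d{dt}\Big(\norm{V^\alpha}_0^2+\int_\Sigma\fa\,(\p^\alpha\zeta\cdot\n)^2\Big)=\int_\Sigma\dt\fa\,(\p^\alpha\zeta\cdot\n)^2+O(\mathcal E_m),
\]
and $\dt\fa\le(\gamma+C)\fa$. The other terms of $\mathcal E_m$ are handled by transport estimates, using $\norm{D\zeta}_m^2\lesssim\mathcal E_m$ and $D\curl^\Phi V=\curl^\Phi V\cdot\nP V$.
\end{proof}

\subsection{Estimates of differences}

Let $\tilde\zeta$ have defect $f$ and pressure $\tilde Q$. Set
\[
w=\tilde\zeta-\zeta,\qquad v=Dw-w\cdot\nP V,\qquad\pi=\tilde Q-Q-w\cdot\nP Q .
\]
Multiplying the momentum equation of $\tilde\zeta$ by $(\nabla\Phi)^{-T}$, we find
\begin{equation}\label{diff}
\begin{cases}
D^2w+(w\cdot\nP)\nP Q+\nP\pi=F:=(\nabla\Phi)^{-T}f^1-(\nP w)^TD^2w\\
\Div^\Phi w=G:=\Div f^2-\big(\det(I+\nP w)-1-\Div^\Phi w\big)\\
\pi=\fa\,w\cdot\n\ \text{ on }\Sigma,\qquad w_3=0\ \text{ on }\Sigma_-.
\end{cases}
\end{equation}
The first equation is the same as $Dv+v\cdot\nP V+\nP\pi=F$. By \eqref{lie}, the quantity
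\[
E=\norm v_0^2+\int_\Sigma\fa\,(w\cdot\n)^2
\]
satisfies
\begin{equation}\label{dE}
E'=-2(v\cdot\nP V,v)+\int_\Sigma\dt\fa\,(w\cdot\n)^2+2(F,v)+2(\pi,DG).
\end{equation}
The identities \eqref{diff} and \eqref{dE} hold for either sign of $a$, and need only a few derivatives of $\zeta$ and $\tilde\zeta$.

\begin{prop}\label{stab}
In addition to the hypotheses of Proposition \ref{high}, assume that $\tn{\zeta(t_0)}_{m+1}\le M$ and that on $[t_0,t_1]$,
\[
\sum_{j\le2}\norm{D^j\tilde\zeta}_m\le M,\qquad\tn{w(t_0)}_1^2+\norm{f^1}_0+\sum_{j\le2}\norm{D^j\Div f^2}_0\le\mathsf e .
\]
There is $C=C(m,M)$ such that, with $K=\delta^{-C}\exp(C\int_{t_0}^{t_1}\gamma)$, the condition $K\mathsf e\le\delta^8$ implies
\[
\tn w_0^2\le K\mathsf e,\qquad\tn w_{m-1}\le K\mathsf e^{1/(2m)}\qquad\text{on }[t_0,t_1].
\]
The same holds backward in time if $-\dt a\le\gamma a$.
\end{prop}

\begin{proof}
Let $\mathcal J=\norm w_0^2+E$ and $\omega=\tn w_3$. Interpolation with the $H^{18}$ bound gives $\omega^3\lesssim\mathcal J^{5/4}$. Since $D^jw$ is bounded in $C^1$ for $j\le2$, one has $\norm F_0+\norm{D^2G}_0\lesssim\mathsf e+\omega$. By \eqref{lie}, the field $Dv-v\cdot\nP V$ has divergence $D^2G$ and is tangent to $\Sigma_-$. Test the equation of $v$ with $\nP(\tilde Q-Q)$, and use Poincar\'e's inequality, whose constant is $\delta^{-1}$. This gives
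\[
\norm\pi_1+\norm{D^2w}_0\lesssim\delta^{-2}(\mathsf e+\omega).
\]
It follows that $\norm F_0\lesssim\delta^{-2}(\mathsf e+\omega^2)$, while $\norm{DG}_0\lesssim\mathsf e+\omega^2$. By \eqref{dE},
\[
\mathcal J'\lesssim\gamma\mathcal J+\delta^{-2}(\mathsf e+\mathcal J^{5/4}),\qquad \mathcal J(t_0)\lesssim\mathsf e.
\]
As long as $\mathcal J\le\delta^8$, the term $\delta^{-2}\mathcal J^{5/4}$ is at most $\mathcal J$. Gronwall's inequality and continuity give the first estimate. The second follows by interpolation with the bound for $\tn\zeta_m$ given by Proposition \ref{high}.
\end{proof}

\subsection{Local theory}\label{sec_local}

We use the following known result, see \cite{Li,CS1} and, for gravity over a flat bottom, \cite[Theorems 1.1 and 1.3]{WZZZ}. (The last reference is written for $y_h\in\mathbb R^2$, and the periodic case is treated in the same way.) \emph{Smooth data with $a>0$ generate a smooth solution on a short time interval. It can be continued, forward or backward, as long as $a$ and the depth have positive lower bounds and the $H^{10}$ norms of $\eta$ and $u$ stay bounded.}

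In our variables it is enough that $a\ge c>0$, $|\nabla\zeta|\le1/2$ and $\tn\zeta_{19}\le M$. Proposition \ref{stab} with $\mathsf e=0$ shows that a smooth solution with $|\nabla\zeta|\le1/2$, $a\ge0$ and $\dt a\le Ca$ is unique among $W^{30,\infty}$ solutions. Together with Lemma \ref{press} and a continuity argument, it also gives continuous dependence on the data in $C^\infty$, on compact time intervals where $a>0$ and $|\nabla\zeta|<1/2$.

\section{The unstable packet}\label{sec_packet}

Let
\[
\ell=n_3\lambda^{-1}\log(1/\delta)+1,\qquad J=[T-\ell,T],\qquad\varpi=(1+x_1^2/L^2+z^2)^{1/2}.
\]
For smooth functions on $J\times\Omega$ we write $F=\cO(A)$ if two conditions hold. First, $F$ is a trigonometric polynomial in $\kappa x_2$ whose degree is bounded independently of $\delta$. Second, for all $\alpha\in\mathbb N^{1+3}$, $j\in\mathbb N$ and $\nu>0$,
\[
\norm{\p^\alpha\av F}_0+\norm{\varpi^j\p^\alpha(F-\av F)}_0\le C_{\alpha,j,\nu,n_3}\,\delta^{-\nu}A\,e^{\lambda(t-T)}\qquad\text{on }J.
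\]
The notation $\cO(\delta^\infty A)$ means $\cO(\delta^nA)$ for every $n$. By the Sobolev inequality, \eqref{b2} and \eqref{b3},
\begin{equation}\label{calc}
\cO(A)\,\cO(A')=\cO(AA'),\qquad(D-D_0)\,\cO(A)=\cO(\delta L^2A),\qquad H\,\cO(A)=\cO(\delta L^2A).
\end{equation}
In the second relation we used that $(h-U)\p_2$ annihilates averages. Let
\[
\Gamma=\{|x_1|\le\delta^{-1/2},\ |z|\le L/2\}.
\]

\begin{lem}\label{frozen}
Let $f^1,f^2=\cO(A)$, with $f_3^2=0$ on $\Sigma_-$. There is $\xi=\cO(A)$ that solves \eqref{lin}, with $\cL$ replaced by $D_0^2$ and $f^1$ replaced by $f^1+\cO(\delta^\infty A)$. The nonzero $x_2$-modes of $\xi-f^2$ and $q-\g f_3^2$ are supported in $\Gamma$, and no new modes appear.
\end{lem}

\begin{proof}
We may assume $f^2=0$ and treat each mode separately. On averages $D_0=\dt$, and we apply Lemma \ref{flat} with zero data at $T-\ell$.

For a mode $e^{in\kappa x_2}$ with $n\ne0$, cut $f^1$ off to $\Gamma$, and solve
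\[
D_0w+w_3U'e_2+\nabla q=f^1,\qquad \Div w=0
\]
for $(x_1,z)\in\mathbb R^2$, with zero data at $T-\ell$. Extend the generator by zero on gradients. It is then bounded on $L^2(\mathbb R^2)$. So are its iterated commutators with $x_1/L$, $z$, $\p_1$ and $\p_z$, because the symbol of the Leray projection has bounded derivatives when $n\ne0$. By Duhamel's formula and induction, the bound in Lemma \ref{shear}(2) holds in every weighted Sobolev norm. Since
\[
\int_{T-\ell}^te^{(\lambda+\nu)(t-t')}e^{\lambda(t'-T)}\,dt'\le\ell e^{\nu\ell}e^{\lambda(t-T)}
\]
and $\nu$ is arbitrary, $w=\cO(A)$. Time derivatives are estimated from the equation. Integrating $D_0\xi=w+\xi_3U'e_2$ from zero data costs only powers of $\ell$. By \eqref{wxi}, $D_0^2\xi+\nabla q=f^1$ and $\Div\xi=0$, and the second component gives $q=\cO(A)$.

Finally, cut $\xi_1$, $\xi_3$ and $q$ off to $\Gamma$, and redefine $\xi_2=-\p_2^{-1}(\p_1\xi_1+\p_3\xi_3)$. The cutoffs act where $\varpi\gtrsim L$, so they cause errors $\cO(\delta^\infty A)$.
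\end{proof}

Set $\theta=\g^{1/2}L$ and $\Theta=\theta L^{1/2}$. Then $\Theta=g^{1/2}\delta^{0.415}$ and $\delta L^2\le\Theta^2$, and $\Theta^3/\g$ is a constant times a positive power of $\delta$.

\begin{prop}\label{packet}
There is a bounded continuous function $b$ on $\mathbb R$, independent of $\delta$ and $n_3$, with $\min b=-2$, and there is a field $\zeta^a=\cO(\Theta)$ with defect $\cO(\delta^{n_3+1})$, such that for $j=0,1$,
\begin{equation}\label{flux}
\sup_{J\times\Sigma}\Big|\dt^j\Big(\dt^2\zeta^a_3-\g\,e^{2\lambda(t-T)}b(x_1/L)\Big)\Big|=o(\g)\qquad\text{as }\delta\to0.
\end{equation}
\end{prop}

\begin{proof}
\emph{Construction.} Let $0\ne\chi\in C_c^\infty(\mathbb R)$ be real, and set
\[
(\zeta^0,q^0)=\theta\,\chi(x_1/L)\re\big(e^{\lambda_*(t-T)+i\kappa x_2}(\hat\xi,\hat q)(z)\big).
\]
This field is divergence free because $\hat\xi_1=0$. Cut it off to $\Gamma$ as in Lemma \ref{frozen}. Then $\zeta^0=\cO(\Theta)$ and
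\[
D_0^2\zeta^0+\nabla q^0=\p_1q^0e_1+\cO(\delta^\infty)=\cO(\Theta/L).
\]
Lemma \ref{frozen} corrects it to a pair $(\zeta^1,q^1)$ supported in $\Gamma$, with
\begin{equation}\label{z1}
\zeta^1=\zeta^0+\cO(\Theta/L),\qquad\Div\zeta^1=0,\qquad D_0^2\zeta^1+\nabla q^1=\cO(\delta^\infty).
\end{equation}
Let $(\zeta^2,q^2)$ be given by Lemma \ref{frozen} for $f^1=-(\nabla\zeta^1)^TD_0^2\zeta^1$ and $f^2=\frac12\zeta^1\cdot\nabla\zeta^1$. Then $\zeta^2=\cO(\Theta^2)$, and by \eqref{calc} the field $\zeta^1+\zeta^2$ has defect $\cO(\Theta^3)$. By \eqref{rule} and \eqref{calc}, each further use of Lemma \ref{frozen} improves the defect by a factor $\Theta$. After finitely many steps we obtain $\zeta^a=\zeta^1+\zeta^2+\cO(\Theta^3)$ with the required defect.

\emph{The mean pressure.} On $\Sigma$ one has $\zeta^1=0$ and $\zeta^2=\av{\zeta^2}$, and the term $\cO(\Theta^3)$ contributes $o(\g)$ to \eqref{flux}. Put $\Pi=\av{q^2-\zeta^1\cdot\nabla q^1}$. By \eqref{z1}, up to errors $\cO(\delta^\infty)$ supported in $\Gamma$,
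\[
\dt^2\av{\zeta_i^2}+\p_i\Pi=\p_j\av{\zeta_j^1D_0^2\zeta_i^1},\qquad\Div\av{\zeta^2}=\tfrac12\p_i\p_j\av{\zeta_i^1\zeta_j^1}.
\]
Take the divergence and use $\dt\av F=\av{D_0F}$. Up to the same errors,
\[
-\Delta\Pi=\p_i\p_jS_{ij},\qquad S_{ij}=\av{D_0\zeta_i^1\,D_0\zeta_j^1},\qquad i,j\in\{1,3\}.
\]
Moreover $\Pi=\g\zeta^2_3$ on $\Sigma$, $\p_3\Pi=0$ on $\Sigma_-$, and $\dt^2\zeta_3^2=-\p_3\Pi$ on $\Sigma$. The Dirichlet datum is $O(\g\Theta^2\delta^{-\nu})$ in every Sobolev norm, so it contributes $o(\g)$ to $\p_3\Pi|_\Sigma$. Green's formula gives
\[
\dt^2\zeta_3^2(t,x_1,0)=\int S_{ij}(t,x')\,\p_{x'_i}\p_{x'_j}\mathcal P(x_1,x')\,dx_1'dx_3'+o(\g),
\]
where $\mathcal P$ is the Poisson kernel of the periodic strip with the Neumann condition at the bottom.

Let $P_d(x)=d/(\pi(x^2+d^2))$. By scaling, the second derivatives of $\mathcal P-P_{|x_3'|}(x_1-x_1')$ are $O(\delta^3)$ for $x'\in\Gamma$. In the same region, the second and third derivatives of $P_{|x_3'|}(x_1-x_1')$ are $O(L^{-3})$ and $O(L^{-4})$. By \eqref{z1},
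\[
S_{ij}=\tfrac12\theta^2e^{2\lambda(t-T)}\chi(x_1/L)^2\,|(\lambda_*+i\kappa U)\hat\xi_3|^2\,\delta_{i3}\delta_{j3},
\]
up to an error whose $L^1$ norm is $O(\delta^{-\nu}\Theta^2/L)=O(\delta^{-\nu}\theta^2)$. Since $\theta^2L^{-3}=\g/L$, we obtain \eqref{flux} for $j=0$, with
\[
b=c\,\chi^2*\p_d^2P_d|_{d=1},\qquad c=\tfrac12\int_{\mathbb R}|(\lambda_*+i\kappa U)\hat\xi_3|^2>0 .
\]
All the estimates remain true after a time derivative, which gives $j=1$. The Fourier transform of $b$ is $ck^2e^{-|k|}\widehat{\chi^2}(k)$. Thus $b$ is nonzero, has integral zero and tends to zero at infinity. It has a negative minimum, and we scale $\chi$ to make this minimum $-2$.
\end{proof}

\section{Extension back to the initial time}\label{sec_past}

Let $T_1=T-n_2\lambda^{-1}\log(1/\delta)$ and $\mathcal I=[0,T_1]$. We use the projections $\PP,\bS,\GG$, the operator $\cG$, the Gevrey norms $[\,\cdot\,]_\rho$ and the notion of an admissible map from Appendix \ref{app}. The norms will be measured in the labels of the background flow:
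\[
\mathfrak X_\rho(\xi)=\sum_{j\le2}[(D^j\xi)\circ\bar X]_\rho,\qquad\mathfrak Y_\rho(f)=[f^1\circ\bar X]_\rho+\mathfrak X_\rho(f^2).
\]
In these labels $D$ becomes $\dt$ and $\nabla$ becomes $\sM^{-T}\nabla$.

\subsection{The linear problem}

\begin{prop}\label{shadow}
There is a linear map $f\mapsto\xi$ that solves \eqref{lin} on $\mathcal I$, with $\xi(0)=f^2(0)$ and
\[
\mathfrak X_{\rho'}(\xi)\le(\rho-\rho')^{-C}\,\mathfrak Y_\rho(f)\qquad\text{for }0<\rho'<\rho\le\delta^C .
\]
\end{prop}

\begin{proof}
\emph{Step 1. Reduction to a force supported in $\cC$.} By Lemma \ref{gev}, the reduction to $f^2=0$ is admissible. With $\xi\circ\bar X=\sM\phi$, the problem becomes
\[
\sM^T(\dt^2+H\circ\bar X)(\sM\phi)+\nabla(q\circ\bar X)=\sM^T(f^1\circ\bar X),\qquad\Div\phi=0,
\]
with the same boundary conditions. Outside $\cC$ the operator acting on $\phi$ is $\dt^2$. Subtract the solution of the flat problem \eqref{flateq} with the same right hand side. This is admissible, and it leaves a force supported in $\cC$. From now on $f^2=0$, and we write $f$ for $f^1$, which is supported in $\cC$.

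\emph{Step 2. Solvability in $L^2$.} In this step $\norm\cdot$ is the norm of $L^2(\mathcal I\times\Omega)$. Write
\[
\cL=\dt^2+2\cB\dt+\cK,\qquad\cB=\bar u\cdot\nabla,\qquad\cB_t=\dt h\,\p_2,\qquad\cK=\cB^2+\cB_t+H .
\]
We look for $\xi=\tau+\sigma$ with $\tau=\PP\tau$ and $\sigma=\bS\sigma$. By \eqref{split}, the equations are
\begin{align}
\PP\cL\tau&=\PP\big(f-(2\cB\dt+\cK)\sigma\big),&&\tau(0)=\tau(T_1)=0,\label{eqT}\\
(\dt^2+2\bS\cB\dt+\cG)\sigma&=\bS\big(f-\cK\sigma-(2\cB\dt+\cK)\tau\big),&&\sigma(0)=\dt\sigma(0)=0.\label{eqS}
\end{align}
The conditions at $t=0$ and $t=T_1$ are our choice.

By \eqref{core} and \eqref{ek}, $\norm\sigma_{H^2(\cC)}\lesssim\norm\sigma_0$. All nonzero $x_2$-frequencies are at least $\kappa$, so also $\norm{\p_2\sigma}_{H^2(\cC)}\lesssim e^{-\kappa L/2}\norm\sigma_0$. In $\cB$, $\cB^2$ and $\cB_t$, every term that contains $h$ also contains $\p_2$. Hence \eqref{b2} gives, with $\beta=C\mu/\delta$,
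\begin{equation}\label{weak}
\norm{\cB\sigma}_0\le\beta\norm\sigma_0,\qquad\norm{\cB^2\sigma}_0+\norm{\cB_t\sigma}_0+\norm{H\sigma}_0\le\beta^2\norm\sigma_0 .
\end{equation}
By duality, $\bS\cB$ has norm at most $\beta$ on $L^2$, and $\bS\cB^2$, $\bS\cB_t$, $\bS H$ have norm at most $\beta^2$.

Let $\mathcal V$ be the space of fields $\tau$ with $\tau\circ\bar X=\sM\phi$ and $\phi\in H_0^1(\mathcal I;\PP L^2)$. Poincar\'e's inequality along particle paths gives $\mu\norm\tau\le\pi^{-1}\norm{D\tau}$. As $H\le\mu^2I$,
\begin{equation}\label{coer}
\int_{\mathcal I}\big(\norm{D\tau}_0^2-(H\tau,\tau)\big)\ge\tfrac12\norm{D\tau}^2 .
\end{equation}
Since $\cB\dt\sigma=D(\cB\sigma)-\cB^2\sigma-\cB_t\sigma$, the weak form of \eqref{eqT} is
\[
\int_{\mathcal I}\big((D\tau,D\tau')-(H\tau,\tau')\big)=-\int_{\mathcal I}\big(2(\cB\sigma,D\tau')+(f+(\cB^2+\cB_t-H)\sigma,\tau')\big),\qquad\tau'\in\mathcal V .
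\]
Given $\sigma\in L^2(\mathcal I;\bS L^2)$, the Lax--Milgram theorem and $\beta\ge\mu$ yield a unique $\tau\in\mathcal V$, with
\[
\norm{D\tau}+\mu\norm\tau\lesssim\mu^{-1}(\norm f+\beta^2\norm\sigma).
\]
Insert $\sigma$ and this $\tau$ into the right hand side of \eqref{eqS}, and write $\cB\dt\tau=\cB D\tau-\cB^2\tau$. The result has norm at most $C\beta^2\mu^{-2}(\norm f+\beta^2\norm\sigma)$.

On $\bS L^2$ the operator $\bS\cB$ is bounded and skew-adjoint, and $\cG\ge\delta^2$. So the initial value problem \eqref{eqS} with this right hand side has a solution $\sigma_{\rm new}$, and the energy $\norm{\dt\sigma_{\rm new}}_0^2+(\cG\sigma_{\rm new},\sigma_{\rm new})$ gives
\[
\norm{\sigma_{\rm new}}\lesssim\delta^{-1}T\beta^2\mu^{-2}(\norm f+\beta^2\norm\sigma)\lesssim\delta^{-C}\norm f+\mu\delta^{-5}\norm\sigma .
\]
As $n_1\ge10$, the affine map $\sigma\mapsto\sigma_{\rm new}$ is a contraction. Its fixed point solves \eqref{eqT}--\eqref{eqS}, and
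\[
\norm\tau+\norm{D\tau}+\norm\sigma+\norm{\dt\sigma}\le\delta^{-C}\norm f .
\]

\emph{Step 3. Regularity of $\sigma$.} Expand $\sigma=\sum\sigma_k(t)\mathbf e_k$ in the basis of Appendix \ref{app}. Then
\begin{equation}\label{sigk}
\sigma_k''+\g|k|\tanh(|k|/\delta)\,\sigma_k=\big(f-(2\cB\dt+\cK)(\tau+\sigma),\mathbf e_k\big).
\end{equation}
The distribution paired with $\mathbf e_k$ is supported in $\cC$ and has order at most two in $x$. By \eqref{ek}, the right hand side is bounded in $L^2(\mathcal I)$ by $\delta^{-C}e^{-|k|}\norm f$. Hence $[\sigma]_1+[\dt\sigma]_1\le\delta^{-C}\norm f$. By Lemma \ref{gev}, the force $\tilde f=f-(2\cB\dt+\cK)\sigma$ in \eqref{eqT} satisfies $[\tilde f\circ\bar X]_\rho\le\delta^{-C}\mathfrak Y_\rho(f)$ for $\rho\le\delta^C$. It is supported in $\cC$.

\emph{Step 4. Regularity of $\tau$.} Write $\tau\circ\bar X=\sM\phi$. Reflect $\phi$, the force and the coefficients across $\Sigma$ and $\Sigma_-$, with $\phi_h$ even and $\phi_3$ odd. Near these planes the coefficients are constant and the force vanishes. So we obtain a variational problem with smooth data, for divergence free fields on a torus. By \eqref{coer} and \eqref{b1}, it is coercive on $H_0^1(\mathcal I;L^2)$ with constant $\delta^C$.

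The space of test fields is now translation invariant, and difference quotients show that $\phi$ is smooth in $x$. Let $\phi_m$ and $f_m$ be the maxima over $|\alpha|=m$ of the $H^1(\mathcal I;L^2)$ norm of $\tilde\p^\alpha\phi$ and of the $L^2$ norm of $\tilde\p^\alpha(\sM^T\tilde f\circ\bar X)$. Differentiating the problem and using \eqref{b1}, we get
\[
\phi_m\le\delta^{-C}\Big(f_m+\sum_{j=1}^m\binom mj\delta^{-Cj}j!^2\phi_{m-j}\Big).
\]
Multiply by $\rho^m/m!^2$ and sum. If $\rho$ is at most a large enough power of $\delta$, the last sum is absorbed, and
\[
\sum_m\frac{\rho^m}{m!^2}\phi_m\le\delta^{-C}\sum_m\frac{\rho^m}{m!^2}f_m .
\]

At each fixed time, the equation expresses the Leray projection of $\sM^T\sM\dt^2\phi$ in terms of the force, $\phi$ and $\dt\phi$. The form $(\sM^T\sM\,\cdot,\cdot)$ is coercive with constant $\delta^C$, so the same argument applies to $\dt^2\phi$. It first gives the bound for $\dt^2\phi$ in $L^2$ in time, hence for $\phi$ and $\dt\phi$ uniformly in time, and then for $\dt^2\phi$ uniformly in time. This bounds $\mathfrak X_{\rho'}(\tau)$. The right hand side of \eqref{sigk} is now bounded uniformly in time. This controls $[\dt^2\sigma]_1$, and hence $\mathfrak X_{\rho'}(\sigma)$.
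\end{proof}

\subsection{An approximate solution with exponentially small defect}

Let $\chi_1(t)$ be a smooth step that vanishes for $t\le T-\ell$ and equals $1$ for $t\ge T-\ell+1$. Extend $\chi_1\zeta^a$ by zero to earlier times.

\begin{prop}\label{past}
One can choose $n_2\ge3$, depending only on $n_1$, so that the following holds for all large $n_3$ and small $\delta$. There is a field $\zeta^b$ on $\mathcal I$, with defect $f$, such that $\zeta^b(0)=0$, $\Div D\zeta^b(0)=0$ and
\[
\sum_{j\le2}\norm{D^j(\zeta^b-\chi_1\zeta^a)}_{s+23}\le\delta^{n_3-C},\qquad\norm{f^1}_0+\sum_{j\le2}\norm{D^j\Div f^2}_0\le2^{-T^2}.
\]
\end{prop}

\begin{proof}
Every $\zeta$ with $\zeta_3=0$ on $\Sigma_-$ has the defect
\begin{equation}\label{can}
\Big((I-\GG)\big(\cL\zeta+\g\nabla\zeta_3+(\nabla\zeta)^TD^2\zeta\big),\ \GG(\zeta+Z(\zeta))\Big),
\end{equation}
which equals $((I-\GG)f^1,\GG f^2)$ for any other defect $f$. On $\mathcal I$, the field $\chi_1\zeta^a$ is $O(\delta^{n_2})$ and its defect \eqref{can} is $O(\delta^{n_3})$, in every Sobolev norm and with all time derivatives. For the second bound, use Proposition \ref{packet} where $\chi_1=1$, and $e^{\lambda(t-T)}\le\delta^{n_3}$ elsewhere.

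Extend $\chi_1\zeta^a$ smoothly across $\Sigma$ and $\Sigma_-$, and remove the spatial frequencies larger than $1/\delta$. Then subtract from the third component its trace on $\Sigma_-$. The resulting field $\zeta^{(0)}$ differs from $\chi_1\zeta^a$ by $O(\delta^n)$, for every $n$ and in every Sobolev norm. Because its frequencies are bounded, $[\dt^j\zeta^{(0)}]_\delta\lesssim\delta^{n_2}$ for $j\le2$.

Let $f^{(0)}$ be its defect \eqref{can}. Consider the two components of $f^{(0)}$ and the first two time derivatives of the second one. They are $O(\delta^{n_3})$ in every Sobolev norm. By Lemma \ref{gev} they are at most $\delta^{-C}$ in $[\,\cdot\,]_\rho$ for some $\rho=\delta^C$. Splitting the series that defines $[\,\cdot\,]_{\delta\rho}$ at $m=n_3$, we see that they are at most $\delta^{n_3-C}$ in that norm. By the last part of Lemma \ref{gev}, there is $\rho_0=\delta^C$, small enough for Proposition \ref{shadow}, with
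\[
\mathfrak X_{\rho_0}(\zeta^{(0)})\le A:=\delta^{n_2-C},\qquad\mathfrak Y_{\rho_0}(f^{(0)})\le\delta^{n_3-C}.
\]

We now iterate many times with a small loss of radius at each step, as in \cite{Ne}. Let $j_*=\lceil T^2\rceil$ and $\rho_j=\rho_0(1-j/(2j_*))$. For $j<j_*$, let $\xi^{(j)}$ be given by Proposition \ref{shadow} for $f^{(j)}$. By \eqref{rule}, the field $\zeta^{(j+1)}=\zeta^{(j)}-\xi^{(j)}$ has defect
\[
f^{(j+1)}=\mathcal N(\zeta^{(j+1)})-\mathcal N(\zeta^{(j)}).
\]
Put $d_j=\mathfrak Y_{\rho_j}(f^{(j)})$. The map $\mathcal N$ is a sum of quadratic and cubic terms, and $\rho_j-\rho_{j+1}\ge\delta^C$. Therefore, as long as $\mathfrak X_{\rho_j}(\zeta^{(j)})\le2A$ and $d_j\le A$,
\[
\mathfrak X_{\rho_{j+1}}(\xi^{(j)})\le\delta^{-C}d_j,\qquad d_{j+1}\le\delta^{-C}A\,d_j .
\]
Fix $n_2$ so that $\delta^{-C}A\le1/2$. For large $n_3$, induction gives $d_j\le2^{-j}\delta^{n_3-C}$ for all $j\le j_*$, and the corrections add up to at most $\delta^{n_3-C}\le A$. Take $\zeta^b=\zeta^{(j_*)}$. Returning to Sobolev norms in the variable $x$ costs a factor $\delta^{-C}$, and both estimates follow.

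Finally, $\zeta^{(0)}$ and $f^{(0)}$ vanish near $t=0$. By induction, $\zeta^{(j)}(0)=0$, and the second component of $f^{(j)}$ vanishes at $t=0$ together with its first time derivative. Differentiating the constraint in \eqref{defect} at $t=0$ gives $\Div D\zeta^b(0)=0$.
\end{proof}

\section{Loss of the Taylor sign condition}\label{sec_loss}

We call a solution of \eqref{lag} \emph{critical} if it is smooth on an interval $[0,T_*]$ with $T_*<2T$, it satisfies $|\nabla\zeta|<1/2$, and
\[
a>0\ \text{ for }t<T_*,\qquad\min a(T_*)=0,\qquad\dt a(T_*)<0\ \text{ on }\{a(T_*)=0\}.
\]
By compactness, a critical solution satisfies $\dt a\le Ca$ and $a\ge c(T_*-t)$, for some $C,c>0$ depending on the solution.

\subsection{One critical solution}\label{sec_one}

\begin{prop}\label{one}
If $n_3$ is large and $\delta$ is small, the solution with $\zeta(0)=0$ and $D\zeta(0)=D\zeta^b(0)$ is critical, and $\tn\zeta_{19}\le\delta^{2/5}$ on $[0,T_*]$.
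\end{prop}

\begin{proof}
The data satisfy the constraints exactly, by Proposition \ref{past}. By uniqueness, the solution is $2\pi/\kappa$-periodic in $x_2$. Let $[0,T_*)$ be the maximal interval on which it is smooth with $a>0$.

\emph{The interval $[0,T_1]$.} As long as $\tn\zeta_{21}\le\delta^2$, Lemma \ref{press} and \eqref{taylor} give $|a-\g|+|\dt a|\lesssim\delta^2=o(\g)$. Apply Proposition \ref{stab} with $m=22$, $M=\gamma=1$, $\tilde\zeta=\zeta^b$ and $\mathsf e=2^{-T^2}$. Since $K\le\delta^{-C}e^{CT}$, we obtain $\tn{\zeta-\zeta^b}_{21}\le\delta^{n_3}$. This improves the assumed bound. Hence $T_*>T_1$, and
\[
\tn{\zeta-\zeta^a}_{21}\le\delta^{n_3-C}\qquad\text{on }[T_1-1,T_1].
\]

\emph{The interval $[T_1,T]$.} Let $w=\zeta^a-\zeta$. Suppose that $\tn w_{19}\le\delta^8$ on $[T_1-1,t]$, where $T_1\le t\le T$ and $t<T_*$. Then $\tn\zeta_{19}\le\delta^{2/5}$, and $\norm{\dt^4w}_2\lesssim1$ by Lemma \ref{press}. Interpolation in time gives $\norm{\dt^jw}_2\lesssim\delta^2$ for $j\le3$. By \eqref{taylor} and \eqref{flux},
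\begin{equation}\label{aa}
a=\g\big(1+e^{2\lambda(t-T)}b(x_1/L)+o(1)\big),\qquad\dt a=2\lambda(a-\g)+o(\g)\le2\lambda a-\lambda\g .
\end{equation}
Apply Proposition \ref{stab} on $[T_1,t]$ with $m=20$, $M=1$, $\gamma=1+2\lambda$, $\tilde\zeta=\zeta^a$ and $\mathsf e=\delta^{n_3-C}$. Now $K\le\delta^{-Cn_2}$. For $n_3$ large compared with $n_2$, we get $\tn w_{19}\le\delta^9$. So the assumed bound and \eqref{aa} hold for all $t\in[T_1,T]$ with $t<T_*$.

Since $\min b=-2$, \eqref{aa} is incompatible with $a(T)>0$. Thus $T_*\le T$. By \eqref{aa}, Proposition \ref{high} and induction on $m$, all Sobolev norms are bounded on $[0,T_*)$, and the solution is smooth on $[0,T_*]$. The local theory forces $\min a(T_*)=0$. By \eqref{aa}, $\dt a\le-\lambda\g$ at the zeros of $a(T_*)$.
\end{proof}

\subsection{Stability of critical solutions}

From now on $\delta$ is fixed, constants may depend on it, and no extra periodicity is assumed.

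\begin{prop}\label{open}
The data that generate critical solutions form an open subset of $\mathcal X$. On this set, $T_*$ and $\sup_{[0,T_*]}(\norm u_{L^\infty}+\norm\eta_{C^1})$ are continuous.
\end{prop}

\begin{proof}
Let $\zeta^*$ be critical, with time $T_*$ and coefficient $a^*$. Choose $c>0$ such that $\dt a^*(T_*)\le-4c$ wherever $a^*(T_*)\le4c$. Let $M=1+\sup\tn{\zeta^*}_{21}$, and take $t_1<T_*$ close to $T_*$. For data close enough to those of $\zeta^*$, depending on $t_1$, the solution $\zeta$ exists on $[0,t_1]$ with $a>0$, and it is as close to $\zeta^*$ there as we wish.

Continue $\zeta$ as long as $a>0$, $|\nabla\zeta|\le1/2$ and $\tn\zeta_{19}\le2M$. Lemma \ref{press} bounds $\dt a$ and $\dt^2a$. So there is $\tau_0>0$, independent of $t_1$, such that for $t_1\le t\le t_1+\tau_0$ the functions $a$ and $\dt a$ are within $c$ of $a^*(T_*)$ and $\dt a^*(T_*)$. Then $\dt a\le-3c$ wherever $a\le3c$, and hence $\dt a\le Ca$ everywhere. Proposition \ref{high} bounds $\tn\zeta_{20}$, and Lemma \ref{press} bounds $\dt(\zeta,D\zeta)$ in $H^{19}$. After decreasing $\tau_0$, the conditions on $|\nabla\zeta|$ and $\tn\zeta_{19}$ cannot fail before $t_1+\tau_0$.

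At a zero of $a^*(T_*)$ we have $a(t_1)\le C(T_*-t_1)$ and $\dt a\le-3c$. So $\min a$ reaches zero at a time in $(t_1,t_1+C(T_*-t_1)/c)$, which precedes $t_1+\tau_0$. Proposition \ref{high} gives smoothness up to that time. Thus $\zeta$ is critical. Continuity follows by letting $t_1\to T_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
In the original variables, the datum of Proposition \ref{one} is
\[
\eta_0=0,\qquad u_0(y)=\delta^{1/100}\big(he_2+\bar v+D\zeta^b\big)(0,y/\delta).
\]
The function $h(0,y/\delta)$ is a vertical translate of a fixed smooth function. By \eqref{b2} and Proposition \ref{past}, the other two terms are bounded in $H^s$ when $n_3$ is large. Hence $\norm{u_0}_{H^s}\lesssim\delta^{1/100}$. Similarly, $\norm u_{L^\infty}+\norm\eta_{C^1}\lesssim\delta^{1/100}$ up to the critical time, which is at most $\delta^{-n_1}$, and $a|_{t=0}=g+o(1)$. Take the largest $\delta\le\varepsilon^{200}$ with $\kappa/(2\pi\delta)\in\mathbb N$, and let $\mathcal U$ be a small neighborhood of this datum. The assertion follows from Proposition \ref{open} and the uniqueness in Section \ref{sec_local}.
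\end{proof}

\section{Nonexistence beyond the critical time}\label{sec_non}

Let $\mathcal F_n$ be the set of data in $\mathcal U$ for which \eqref{lag}, with the labels \eqref{moser}, has a solution $(\zeta,Q)$ on $[0,T_*+1/n]$ whose space-time $W^{30,\infty}$ norm is at most $n$. It is closed in $\mathcal U$, by the Arzel\`a--Ascoli theorem and the continuity of $T_*$.

\begin{prop}\label{empty}
Each $\mathcal F_n$ has empty interior.
\end{prop}

\begin{proof}
Suppose that $\mathcal F_n$ has an interior point, and let $\zeta$ be a corresponding solution. By uniqueness it agrees with the critical solution on $[0,T_*]$. Let $x_0\in\Sigma$ be a zero of $a(T_*)$. Then
\begin{equation}\label{x0}
\fa=0,\qquad\nabla_h\fa=0,\qquad\dt\fa<0\qquad\text{at }(T_*,x_0).
\end{equation}
Let $k\to\infty$, and set $t_1=T_*-1/k$ and $\epsilon=e^{-(\log k)^2}$. Constants below are independent of $k$.

\emph{Step 1. A surface wave.} Choose $c(t)\in\mathbb C$, with $\operatorname{Im}c<0$, such that the vector
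\[
\mathbf m(t)=\nP(x_1+c(t)x_3)|_{x=x_0}
\]
satisfies $\mathbf m\cdot\mathbf m=0$. Solving this quadratic equation for $c$ shows that $i\,\mathbf m\cdot\n(t,x_0)$ is real and positive. The real and imaginary parts of $\mathbf m$ are orthogonal and have equal length. So the unit vector $\mathbf b(t)$ along $\re\mathbf m\times\operatorname{Im}\mathbf m$ satisfies $i\,\mathbf b\times\mathbf m=\mathbf m$. With a real cutoff $\chi_0$ equal to $1$ near the origin, set
\[
\phi=\chi_0(k^{1/2}(x-x_0))\,e^{ik(x_1+c(t)x_3)},\qquad\psi=\re(i\,\mathbf b\times\nP\phi),\qquad\varrho=\fa(t,x_h)\,\psi\cdot\n .
\]
Then $\Div^\Phi\psi=0$ and $\norm\phi_0\sim k^{-1}$. Also $\psi=\re(ik\phi\,\mathbf m)+O(k^{-1/2})$ in $L^2$, and so $\norm\psi_0\sim1$. On the support of $\psi$ we have $D=\dt$, and a time derivative of the exponential produces only a factor $kx_3$. Thus $\norm{D\psi}_0+\norm{D^2\psi}_0\lesssim1$.

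For $|t-T_*|\le k^{-1/4}$, \eqref{x0} gives $|\fa|+|\nabla_h\fa|\lesssim k^{-1/4}$ and $|\fa-\fa(t,x_0)|\lesssim k^{-3/4}$ on the support of $\psi$. Therefore
\begin{equation}\label{rho}
\norm{\nP\varrho-k\alpha(t)\psi}_0\lesssim k^{1/4},\qquad\alpha(t):=(i\,\mathbf m\cdot\n\,\fa)(t,x_0).
\end{equation}
The function $\alpha$ is real, with $\alpha(T_*)=0$ and $\alpha'(T_*)<0$.

\emph{Step 2. The perturbed solution.} Let $\tilde\zeta$ be the solution with $\tilde\zeta=\zeta$ and $D\tilde\zeta=D\zeta+\epsilon\psi$ at $t_1$. Put $w=\tilde\zeta-\zeta$, and solve backward. Fix $m\ge20$. As long as $\tn w_{m-1}\le k^{-2}$, Lemma \ref{press} gives $\tilde a\ge c(T_*-t)$ and $|\dt\tilde a|\le C$. Apply Proposition \ref{stab} backward, with the roles of $\zeta$ and $\tilde\zeta$ exchanged and with $\gamma=1+C/(T_*-t)$. Here $K\le k^{C_m}$ and $\mathsf e\le\epsilon^2k^C$. It follows that $\tilde\zeta$ exists on $[0,t_1]$, with
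\begin{equation}\label{backw}
\norm w_0\le\epsilon k^C,\qquad\tn w_{m-1}\le k^{C_m}\epsilon^{1/m}\qquad\text{on }[0,t_1].
\end{equation}
As $m$ is arbitrary, the initial data of $\tilde\zeta$ converge in $\mathcal X$ to those of $\zeta$. For large $k$ they belong to $\mathcal F_n$, and their critical times converge to $T_*$. The labels of $\tilde\zeta$ differ from \eqref{moser} by a diffeomorphism that tends to the identity in $C^\infty$. Hence $\tilde\zeta$ extends to a solution on $[0,T_*+1/(2n)]$ that is bounded in $W^{30,\infty}$ uniformly in $k$.

We use \eqref{diff} and \eqref{dE} with $f=0$. For $t\ge t_1$, let $\omega(t)=\norm w_{C^2([0,t]\times\Omega)}$. The embedding $H^5\subset C^2$ in four dimensions and interpolation with $H^{30}$ give
\begin{equation}\label{om}
\omega(t)\lesssim\sup_{[0,t]}\norm w_0^{5/6}.
\end{equation}
By \eqref{diff}, $|F|+|G|+|DG|\lesssim\omega^2$ and $|\pi|\lesssim\omega$.

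\emph{Step 3. An upper bound.} We claim that
\begin{equation}\label{upper}
\norm w_0\lesssim\epsilon k^{-1/6}\qquad\text{on }[t_1,t_1+k^{-1/4}].
\end{equation}
Since $\zeta$ is critical, $\dt\fa<C_0\fa$ on $\Sigma$ at time $T_*$ for every large $C_0$. Fix such a $C_0$ with $C_0\ge2\norm{\nP V}_{L^\infty}$. The inequality persists for $t$ near $T_*$, although $\fa$ changes sign. So \eqref{dE} gives $E'\le C_0E+C\omega^3$, and hence $E\le C(\epsilon^2+\omega^3)$. By \eqref{diff},
\[
\frac{d^2}{dt^2}\norm w_0^2=2\norm{Dw}_0^2-2\int_\Sigma\fa\,(w\cdot\n)^2+O(\norm w_0^2+\omega^3).
\]
The boundary integral equals $E-\norm v_0^2$. Thus $Y=\norm w_0^2+\epsilon^2k^{-1/3}$ satisfies
\begin{equation}\label{Y}
Y''\ge4\norm{Dw}_0^2-CY^{1/2}\norm{Dw}_0-Ck^{1/3}Y-C\omega^3 .
\end{equation}

Suppose that $Y(t)=2Y(t_1)\exp(k^{1/4}(t-t_1))$ at a first time $t_2\le t_1+k^{-1/4}$. Then $Y(t_2)=\max_{[t_1,t_2]}Y$, and $\mathsf r=Y'/Y$ satisfies $\mathsf r(t_2)\ge k^{1/4}$. After $t_2$, as long as $\mathsf r\ge k^{1/4}/2$, the function $Y$ increases. Since $Y$ is bounded, \eqref{backw} and \eqref{om} then give
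\[
\omega^3\lesssim(\epsilon^2k^C+Y)^{5/4}\lesssim Y .
\]
The quotient $\mathsf p=\norm{Dw}_0/Y^{1/2}$ is at least $\mathsf r/2$, which is large. So \eqref{Y} implies
\[
\mathsf r'\ge4\mathsf p^2-C\mathsf p-\mathsf r^2-Ck^{1/3}\ge-C\mathsf r-Ck^{1/3}.
\]
It follows that $\mathsf r\ge k^{1/4}/2$ on all of $[t_2,t_2+k^{-1/6}]$. At the end of this interval,
\[
Y\ge\epsilon^2k^{-1/3}\exp(k^{1/12}/2)\to\infty .
\]
This contradicts the uniform bound of Step 2. So there is no such $t_2$, and \eqref{upper} holds.

\emph{Step 4. A lower bound.} Let $\beta_0=(w,\psi)$ and $\beta_1=(Dw,\psi)-(w,D\psi)$. Two integrations by parts give
\[
(\nP\pi,\psi)=\int_\Sigma(w\cdot\n)\,\varrho=(w,\nP\varrho)+(G,\varrho).
\]
On $[t_1,t_1+k^{-1/4}]$ we have $\omega^2\lesssim(\epsilon k^C)^{5/3}\le\epsilon$. Hence \eqref{diff}, \eqref{rho} and \eqref{upper} yield
\[
\beta_0'=\beta_1+O(\epsilon k^{-1/6}),\qquad\beta_1'=-k\alpha\beta_0+O(\epsilon k^{1/12}),
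\]
with $\beta_0(t_1)=0$ and $\beta_1(t_1)=\epsilon\norm{\psi(t_1)}_0^2\ge c\epsilon$. The second error integrates to $O(\epsilon k^{-1/6})$. On $[t_1,T_*]$ one has $|k\alpha|\lesssim1$, so $\beta_0(T_*)>0$ and $\beta_1(T_*)\ge c\epsilon/2$.

For $\tau=t-T_*\ge0$ we have $-\alpha\gtrsim\tau$. As long as $\beta_0\ge0$, it follows that $\beta_0'\gtrsim\epsilon$. So $\beta_0$ stays positive, and $\beta_0\gtrsim\epsilon\tau$. Inserting this into the second equation gives $\beta_0'\gtrsim\epsilon(1+k\tau^3)$, and then $\beta_0\gtrsim\epsilon k\tau^4$. At $\tau=k^{-1/4}/2$ we get $\norm w_0\gtrsim\beta_0\gtrsim\epsilon$, which contradicts \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
The flow map of a $C^{30}$ solution is of class $C^{30}$. So a datum in $\mathcal U$ that has such a solution beyond $T_*$ belongs to some $\mathcal F_n$. By Proposition \ref{empty}, the union of these sets is meagre. Since $\mathcal X$ is a Baire space, its complement in $\mathcal U$ is dense in $\mathcal U$. The last statement of the theorem follows because $s$ and $\varepsilon$ are arbitrary.
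\end{proof}

\appendix

\section{Analytic tools}\label{app}

Let $\tilde\p=(\p_1,\p_2,\frac14\p_3)$ and $|F|_m=\max_{|\alpha|=m}\|\tilde\p^\alpha F\|_0$. The factor $\frac14$ makes the constant in Lemma \ref{flat} independent of $m$.

\subsection{Hodge decomposition and the flat problem}

In $L^2(\Omega)$ we have $I=\PP+\bS+\GG$, where the three terms are orthogonal projections with the following ranges:
\begin{itemize}
\item for $\PP$, the divergence free fields tangent to $\Sigma$ and $\Sigma_-$;
\item for $\bS$, the gradients of harmonic functions with zero normal derivative on $\Sigma_-$;
\item for $\GG$, the gradients of functions that vanish on $\Sigma$.
\end{itemize}
The range of $\bS$ has an orthonormal basis $\mathbf e_k$, indexed by the nonzero horizontal frequencies, with $\mathbf e_k$ proportional to $\nabla(e^{ik\cdot x_h}\cosh(|k|(x_3+\delta^{-1})))$. These fields are orthogonal on every horizontal plane, and direct integration gives
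\begin{equation}\label{ek}
\norm{\p^\alpha\mathbf e_k}_{L^2(\{x_3\le-d\})}\le|k|^{|\alpha|}e^{-|k|d}.
\end{equation}
Let $\cG=\g|\nabla_h|\tanh(|\nabla_h|/\delta)$. Since $|k|\ge2\pi\delta$, we have $\cG\ge\delta^2$ on $\bS L^2$ for small $\delta$. If $\Div\xi=0$ and $\xi_3=0$ on $\Sigma_-$, then $\bS(\g\nabla\xi_3)=\cG\bS\xi$. For such $\xi$ it follows that
\begin{equation}\label{split}
F+\nabla q=0\text{ for some $q$ with }q|_\Sigma=\g\xi_3\quad\Longleftrightarrow\quad\PP F=0,\ \ \bS F+\cG\bS\xi=0 .
\end{equation}

\begin{lem}\label{flat}
One has $|\PP F|_m+|\bS F|_m+|\GG F|_m\le C|F|_m$, with $C$ independent of $m$ and $\delta$. The problem
\begin{equation}\label{flateq}
\dt^2\xi+\nabla q=f,\quad\Div\xi=0,\qquad q=\g\xi_3\text{ on }\Sigma,\qquad\xi_3=0\text{ on }\Sigma_-,
\end{equation}
with zero data at $t_0$, has a solution satisfying
\[
|\xi|_m+|\dt\xi|_m\le C\int_{t_0}^t(1+t-t')|f(t')|_m\,dt',\qquad|\dt^2\xi|_m\le C(|f|_m+|\xi|_{m+1}).
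\]
\end{lem}

\begin{proof}
The projections commute with horizontal derivatives. For $w=\PP F$ or $w=\bS F$ we have $\Div w=0$, and $\curl w$ equals $\curl F$ or $0$. Hence, after any differentiation, $|\p_3w|\le|\p_1w|+|\p_2w|+|\curl w|$. For $|\alpha|=m$ with $\alpha_3\ge1$, this gives $\|\tilde\p^\alpha w\|_0\le\frac12|w|_m+C|F|_m$, and the first claim follows. By \eqref{split}, a solution of \eqref{flateq} is
\[
\xi(t)=\int_{t_0}^t\Big((t-t')\PP+\cG^{-1/2}\sin\big((t-t')\cG^{1/2}\big)\bS\Big)f(t')\,dt',
\]
and $\dt^2\xi=(\PP+\bS)f-\cG\bS\xi$. The estimates follow because $\cG$ is a horizontal Fourier multiplier.
\end{proof}

\subsection{Gevrey norms}

For functions on $\mathcal I\times\Omega$ and $0<\rho\le1$, let
\[
[F]_\rho=\sum_{m\ge0}\frac{\rho^m}{m!^2}\sup_{\mathcal I}|F|_m .
\]
A linear or multilinear map is \emph{admissible} if there is $C\ge1$ such that, for $0<\rho'<\rho\le\delta^C$, the $[\,\cdot\,]_{\rho'}$ norm of its value is at most $(\rho-\rho')^{-C}$ times the product of the $[\,\cdot\,]_\rho$ norms of its arguments. Compositions of admissible maps are admissible, and factors $\delta^{-C}$ can be absorbed.

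\begin{lem}\label{gev}
The following maps are admissible: spatial derivatives, products, multiplication by the coefficients in \eqref{b1}, the projections $\PP,\bS,\GG$, and the map $f\mapsto(\xi,\dt\xi,\dt^2\xi)$ of Lemma \ref{flat}. Moreover, for each $C_1$ there is $C$ such that $[F\circ\bar X]_{\delta^C}\le\delta^{-C}[F]_{\delta^{C_1}}$.
\end{lem}

\begin{proof}
For derivatives, use $\sup_m(m+1)^2\rho'^m\rho^{-m-1}\lesssim(\rho-\rho')^{-2}$. For products, use the Leibniz rule, the inequality $\binom mjj!^2(m-j)!^2\le m!^2$, and $H^2\subset L^\infty$ on one factor. Multiplication by the coefficients is treated in the same way. The next two cases follow from Lemma \ref{flat} and $T=\delta^{-n_1}$. For the last claim, the Sobolev inequality gives $|\p^\alpha F|\le\delta^{-C(1+|\alpha|)}|\alpha|!^2[F]_{\delta^{C_1}}$. By \eqref{b1} and the Fa\`a di Bruno formula, $F\circ\bar X$ obeys a bound of the same form with a larger $C$. The volume of $\Omega$ is $\delta^{-3}$, so summation finishes the proof.
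\end{proof}

\end{document}
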